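# On the oriented chromatic number of graphs of bounded degree

Claude

*Autonomous unpublished manuscript*

**Abstract.** An **oriented colouring** of an oriented graph is a proper vertex colouring in which all arcs between any two colour classes have the same direction. Let $\chi_o(\Delta)$ be the least number of colours that suffices for every oriented graph of maximum degree at most $\Delta$. In 1997, Kostochka, Sopena and Zhu proved that $2^{\Delta/2}\le\chi_o(\Delta)\le 2\Delta^22^\Delta$. We show that the lower bound is asymptotically exact, that is, $\chi_o(\Delta)=(1+o(1))2^{\Delta/2}$. More generally, for coloured mixed graphs with $p\ge 2$ types of adjacency, the corresponding number is $(1+O(\Delta^{-1/1000}))p^{\Delta/2}$. Our colourings are related to the parity rule for inversions.

## 1 Introduction

Graphs are finite and simple. We write $[k]$ for $\{1,\dots,k\}$ and $N(v)$ for the neighbourhood of $v$ in the underlying graph.

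An **oriented colouring** of an oriented graph $D$ is a proper vertex colouring such that the direction of every arc is determined by the colours of its ends. Equivalently, it is a homomorphism from $D$ to a tournament. The **oriented chromatic number** $\chi_o(D)$ is the least number of colours in such a colouring. The notion goes back to Courcelle [8].

### 1.1 Oriented chromatic number versus maximum degree

Let $\chi_o(\Delta)$ be the maximum of $\chi_o(D)$ over all oriented graphs of maximum degree at most $\Delta$. Sopena [21] showed that $\chi_o(\Delta)\le(2\Delta-1)4^{\Delta-1}$, and this was soon improved.

**Theorem 1.1** (Kostochka, Sopena and Zhu [17]). $2^{\Delta/2}\le\chi_o(\Delta)\le2\Delta^22^\Delta$.

The best published upper bound we know of is $(2\ln2+o(1))\Delta^22^\Delta$. It is due to Clow and Stacho [7], who ask how far it is from the truth. For random $\Delta$-regular oriented graphs, Gunderson and Nir [13] obtained the bound $O(e^{\Delta/2})$. We determine $\chi_o(\Delta)$ asymptotically, including the leading constant.

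**Theorem 1.2.** $\chi_o(\Delta)=(1+O(\Delta^{-1/1000}))\,2^{\Delta/2}$.

There are finitely many tournaments of a given order, and disjoint unions preserve a bound on the degree. So a single target serves for all graphs.

**Corollary 1.3.** *There is a tournament of order $(1+o(1))2^{\Delta/2}$ to which every oriented graph of maximum degree at most $\Delta$ has a homomorphism.*

This tournament contains every tournament of order $\Delta+1$. Corollary 1.3 thus extends the theorem of Alon [1] that a smallest tournament containing all tournaments of order $k$ has $(1+o(1))2^{(k-1)/2}$ vertices. That number had earlier been found up to a constant factor by Alstrup, Kaplan, Thorup and Zwick [3].

### 1.2 Coloured mixed graphs

Following Nešetřil and Raspaud [19], an **$(n,m)$-graph** is a graph in which each edge is either an arc with one of $n$ colours or an undirected edge with one of $m$ colours. An ordered pair of adjacent vertices then has one of $p=2n+m$ **types**. We denote it by $\pi(u,v)$, and note that it determines $\pi(v,u)$.

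A **colouring** of an $(n,m)$-graph is a proper vertex colouring such that $\pi(u,v)$ is determined by the colours of $u$ and $v$. We define $\chi_{n,m}(\Delta)$ in the same way as $\chi_o(\Delta)$, so that $\chi_o=\chi_{1,0}$.

Das, Nandi and Sen [9] extended Theorem 1.1 to this setting, with the same gap between the exponents $\Delta/2$ and $\Delta$. For $n=0$, results of Guśpiel and Gutowski [14] give a bound $C(\Delta)p^{\lceil\Delta/2\rceil}$, in which $C(\Delta)$ grows faster than exponentially. Theorem 1.2 is a special case of the following.

**Theorem 1.4.** *Let $n$ and $m$ be fixed, with $p=2n+m\ge2$. Then*
$$p^{\Delta/2}\le\chi_{n,m}(\Delta)\le(1+O(\Delta^{-1/1000}))\,p^{\Delta/2}.$$

The lower bound is the known counting argument. A $\Delta$-regular graph of order $N$ underlies $p^{N\Delta/2}$ different $(n,m)$-graphs, and at most $j^Np^{j^2}$ of them have a colouring with $j$ colours. If $j<p^{\Delta/2}$, this is a vanishing proportion as $N\to\infty$. The argument also gives the asymptotic value in the model of Gunderson and Nir.

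**Corollary 1.5.** *Fix $\Delta$, and orient a $\Delta$-regular graph of order $N$ uniformly at random. With probability tending to $1$ as $N\to\infty$, its oriented chromatic number is $(1+O(\Delta^{-1/1000}))2^{\Delta/2}$.*

We have not optimised the exponent $1/1000$.

**Problem 1.6.** What is the order of magnitude of $2^{-\Delta/2}\chi_o(\Delta)-1$?

### 1.3 Colourings and inversions

To **invert** a set of vertices is to reverse every arc inside it [5]. Our construction resembles the way Bang-Jensen, Costa Ferreira da Silva and Havet [4] analyse a family of inversions. Whether an arc is reversed depends only on the parity of the number of sets containing both its ends. Hence all arcs between two cells of the Venn diagram of the family are treated alike.

Havet, Hörsch and Rambaud [15] noticed that the cells therefore yield oriented colourings. If any two orientations of a graph differ by at most $\ell$ inversions, then $(2\ell+1)2^\ell$ colours suffice. As $K_{\Delta+1}$ needs $\ell=\Delta$, this cannot give a bound below $2^\Delta$.

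We use many sets, but keep the number of non-empty cells small. In [4], two inversions reverse the arcs between a vertex and its out-neighbours. Likewise, for disjoint sets $X$ and $X'$, inverting $X\cup X'$, $X$ and $X'$ reverses exactly the arcs between $X$ and $X'$.

Give each vertex $u$ an identifier $\iota(u)$, different from those of its neighbours, a seed $\sigma_u$ and a binary vector $x_u$. Fix a binary vector $\kappa(\sigma,i)$ for each seed $\sigma$ and identifier $i$. Orient all edges towards the larger identifier. Then, for all $\sigma$, $i$ and $j$, reverse the arcs between
$$\{u:\iota(u)=i,\ \sigma_u=\sigma,\ (x_u)_j=1\}\quad\text{and}\quad\{v:\iota(v)\ne i,\ \kappa(\sigma,\iota(v))_j=1\}.$$
By the parity rule, $uv$ is reversed if and only if
$$x_u\cdot\kappa(\sigma_u,\iota(v))+x_v\cdot\kappa(\sigma_v,\iota(u))=1.$$
The triples $(\iota(u),\sigma_u,x_u)$ form an oriented colouring of the result. Reaching a given orientation amounts to solving a linear system with one equation per edge. We study such systems in Section 2.

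To get the leading constant $1$, a typical vertex may waste only $o(1)$ bits of its colour. So its identifier and seed must themselves encode edges. We arrange this in Section 5, with the sampling lemmas of Section 3 and the special vertices chosen in Section 4. In Sections 6 and 7 we share out the remaining edges so that no vertex is overloaded.

Several ingredients are adapted from elsewhere. Storing data as the solution of a random linear system is standard in retrieval data structures [10]. Replacing local matrices one at a time while preserving rank is used in network coding [16]. Alstrup et al. [3] make the index of a vertex carry adjacency information, by a different method. Our separate treatment of twins plays a role similar to that of the highly symmetric graphs in [1].

## 2 Properties of parity systems

In this section, we show that the above linear system is solvable when its equations can be shared fractionally among the vertices.

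From now on, $p$ is fixed, $\Delta$ is sufficiently large, and $\log$ is to base $p$. Implicit constants depend only on $p$. We use the Lovász Local Lemma [2] and the inequalities of Chernoff, Hoeffding, Bernstein and McDiarmid [6] in their usual forms.

We identify the $p$ types with the elements of the ring $\Gamma=\prod\mathbb F_q$, where $q$ runs over the prime factors of $p$ with multiplicity. Linear algebra over $\Gamma$ is done separately over each of these fields. For oriented graphs, $\Gamma=\mathbb F_2$.

Let $I$ be a set of at most $2^\Delta$ **identifiers**, and let $[M]$, with $M\ge\Delta^4$, be the set of **seeds**. Given $\kappa:[M]\times I\to\Gamma^\Delta$, let $\kappa_t(\sigma,i)$ consist of the first $t$ coordinates of $\kappa(\sigma,i)$.

Let $S,X\subseteq I$ be disjoint. A seed $\sigma$ is **$(t,S,X)$-good** if, over each field of $\Gamma$, every $F$ with $S\subseteq F\subseteq S\cup X$ satisfies
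$$\operatorname{rk}F\ge|F|-\tfrac14|F\cap X|\quad\text{or}\quad\operatorname{rk}F\ge t-\tfrac14|X\setminus F|.\tag{1}$$
Here $\operatorname{rk}F$ is the rank of the vectors $\kappa_t(\sigma,i)$, $i\in F$.

**Lemma 2.1.** *There is a map $\kappa$ such that the following hold for all $t\in[\Delta]$.*

(i) *Let $F\subseteq I$ with $|F|\le\Delta$, and let $U$ be a submodule of $\Gamma^F$ that embeds in $\Gamma^t$. For some seed $\sigma$, the map $u\mapsto\sum_{i\in F}u_i\kappa_t(\sigma,i)$ is injective on $U$.*

(ii) *If $S,X\subseteq I$ are disjoint, $|S|+|X|\le\Delta$ and $|X|\ge\Delta^{0.8}$, then at most $M/\Delta$ seeds are not $(t,S,X)$-good.*

*Proof.* Choose $\kappa$ uniformly at random. There are $2^{O(\Delta^2)}$ choices of $(t,F,U)$ and of $(t,S,X)$. So it suffices to show that each of them fails with probability at most $2^{-\Delta^3}$.

(i) Over one field, a given seed succeeds with probability at least $\prod_{j\ge1}(1-2^{-j})>1/4$. It therefore succeeds over $\Gamma$ with probability at least $p^{-2}$. All seeds fail with probability at most $(1-p^{-2})^M$.

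(ii) Fix a seed, a field $\mathbb F_q$ and a set $F$. The space $\mathbb F_q^t$ has at most $4q^{d(t-d)}$ subspaces of dimension $d$. Hence, for $0\le d\le\min\{t,|F|\}$,
$$\Pr(\operatorname{rk}F\le d)\le4\cdot2^{-(t-d)(|F|-d)}.$$
Put $j=|F\cap X|$ and $j'=|X\setminus F|$. If (1) fails, then $|F|-\operatorname{rk}F\ge(j+1)/4$ and $t-\operatorname{rk}F\ge(j'+1)/4$. With $i=\min\{j,j'\}$, this has probability at most $4\cdot2^{-(i+1)|X|/32}$.

At most $2\Delta^i$ sets $F$ have a given value of $i$. So the seed fails to be good with probability at most $2^{-\sqrt\Delta}$. Different seeds behave independently, and more than $M/\Delta$ of them fail with probability at most $(e\Delta2^{-\sqrt\Delta})^{M/\Delta}\le2^{-\Delta^3}$. ∎

Fix such a map $\kappa$. A **parity system** is a graph $H$ of maximum degree at most $\Delta$ together with the following data.

- Each vertex $v$ has an identifier $\iota(v)\in I$ and a **capacity** $t_v\in[\Delta]$. The map $\iota$ is injective on every neighbourhood.
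- Each vertex is either **rigid** or **free**, and each rigid vertex $v$ has a prescribed seed $\sigma_v$.
- Each edge has one or both of its ends as **owners**. In the latter case it is **joint**. No edge has two rigid owners.

Let $S_v$ (resp. $X_v$) be the set of the $\iota(u)$ such that $uv$ is owned by $v$ alone (resp. is joint).

A **sharing** gives each owner $v$ of an edge $e$ a **share** $\alpha_v(e)$. The shares of each edge must sum to $1$, and those of a joint edge must lie in $[1/4,3/4]$. The **load** of a vertex is the sum of its shares.

**Lemma 2.2.** *Assume that $\sigma_v$ is $(t_v,S_v,X_v)$-good for every rigid vertex $v$, and that in some sharing every vertex $v$ has load at most $t_v$. Then seeds can be chosen for the free vertices so that, for every $b:E(H)\to\Gamma$, there are vectors $x_v\in\Gamma^{t_v}$ with*
$$\sum_{v\text{ owner of }e}x_v\cdot\kappa_{t_v}(\sigma_v,\iota(e-v))=b(e)\qquad\text{for all }e\in E(H),\tag{2}$$
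*where $e-v$ is the end of $e$ other than $v$.*

*Proof.* Let $E_v$ be the set of edges owned by $v$. We identify each of them with the identifier of its other end. For rigid $v$, define $T_v:\Gamma^{E_v}\to\Gamma^{t_v}$ by $T_v(u)=\sum_iu_i\kappa_{t_v}(\sigma_v,i)$.

**Claim.** *There are linear maps $T_v:\Gamma^{E_v}\to\Gamma^{t_v}$ for the free vertices such that $T:u\mapsto(T_v(u|_{E_v}))_v$ is injective on $\Gamma^{E(H)}$.*

*Proof.* We work over one field of $\Gamma$. Put on $E_v$ the matroid of the vectors $\kappa_{t_v}(\sigma_v,i)$ if $v$ is rigid, and the matroid with rank function $\min\{|F|,t_v\}$ if $v$ is free.

We check that $\alpha_v(F)\le\operatorname{rk}_vF$ for all $F\subseteq E_v$. This is clear if $v$ is free. If $v$ is rigid, we may assume $S_v\subseteq F$, since adding an element of $S_v$ raises $\alpha_v(F)$ by $1$ and the rank by at most $1$. Now $\alpha_v(F)\le|F|-\frac14|F\cap X_v|$ and $\alpha_v(F)\le t_v-\frac14|X_v\setminus F|$, so (1) gives the inequality.

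Summing over $v$ gives $|F|\le\sum_v\operatorname{rk}_v(F\cap E_v)$ for all $F\subseteq E(H)$. By the matroid partition theorem [11], this implies that $E(H)$ has a partition into sets $E'_v\subseteq E_v$, each independent in the matroid of $v$.

For free $v$, let $T_v$ list the coordinates in $E'_v$, padded with zeros. Suppose $T(u)=0$. Then $u$ vanishes on $E'_v$ for every free $v$. If $v$ is rigid, each edge of $E_v\setminus E'_v$ lies in the part of a free vertex. So $u|_{E_v}$ is supported on the independent set $E'_v$, and it vanishes too. ◊

We now treat the free vertices one at a time. Let $v$ be the current one. Let $U$ be the set of restrictions to $E_v$ of the vectors $u$ with $T_w(u|_{E_w})=0$ for all $w\ne v$. As $T$ is injective, $T_v$ embeds $U$ in $\Gamma^{t_v}$. Choose $\sigma_v$ by Lemma 2.1 (i), and replace $T_v$ by the map given by this seed. A vector in the kernel of the new $T$ vanishes on $E_v$, so it is in the kernel of the old $T$. Hence $T$ remains injective.

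At the end, $T$ is the transpose of the matrix of (2). That matrix is therefore surjective. ∎

## 3 Two sampling lemmas

The first lemma is the Poisson functional representation of Li and El Gamal [18]. Let $Q$ be a distribution with full support on a finite set. A **codebook** is a sequence $(\tau_j,H_j)_{j\ge1}$, where $\tau_1<\tau_2<\cdots$ is a Poisson process of rate $1$ and the $H_j$ are independent samples from $Q$. We discard the null event that some element never occurs.

**Lemma 3.1** (Li and El Gamal [18]). *Let $W\ge0$ have mean $1$ under $Q$, and let $J$ be the least index minimising $\tau_j/W(H_j)$. Then $H_J$ has density $W$ with respect to $Q$, and $\tau_J/W(H_J)$ is exponential with mean $1$.*

*Proof.* The times at which the elements $h$ first occur are independent exponentials with rates $Q(h)$. After division by $W(h)$, their rates are $W(h)Q(h)$, and these sum to $1$. ∎

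The second lemma combines the sampling argument of Newman [20] with the Local Lemma. It will let a vertex specify a whole codebook with few symbols.

**Lemma 3.2.** *Let $G$ have maximum degree at most $\Delta$, let $\rho\ge1$ be an integer, and put $N=\Delta^{2\rho+1}$. Let $(\omega_v)_{v\in V(G)}$ be independent and identically distributed. For each $v$, consider a bad event of the form $(\omega_{u_1},\dots,\omega_{u_j})\in\mathcal B_v$, where $u_1,\dots,u_j$ is an enumeration of the ball of radius $\rho$ around $v$.*

*Assume that there are at most $2^{N^2}$ distinct sets $\mathcal B_v$, and that each bad event has probability at most $1/(10N)$. Then some assignment of values to the $\omega_v$ avoids all bad events and uses at most $N^7$ distinct values.*

*Proof.* Draw a list of $N^7$ independent samples. For a set $\mathcal B_v$, consider the proportion of $j$-tuples from the list, with repetitions allowed, that belong to it. As $j\le N$, its mean is at most $1/(10N)+N^{-5}$, and changing one sample changes it by at most $N^{-6}$. By McDiarmid's inequality, it exceeds $1/(4N)$ with probability at most $e^{-N^3/50}$. So there is a list for which all these proportions are at most $1/(4N)$.

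Now choose the $\omega_v$ independently and uniformly from this list. Each bad event shares variables with fewer than $N$ others, so the Local Lemma applies. ∎

## 4 Special vertices

Every $(n,m)$-graph of maximum degree at most $\Delta$ is a subgraph of a $\Delta$-regular one. For the rest of the paper, we fix a $\Delta$-regular $(n,m)$-graph $G$ and set
$$\lambda=\Delta^{1/1000},\quad\delta=1/\lambda,\quad\varepsilon=\Delta^{-0.1},\quad s=\lceil\lambda^2\rceil,\quad k=\lceil\lambda^{18}\rceil,\quad L=\lambda^{19}.$$
We also choose greedily a map $c:V(G)\to[\Delta^4+1]$ that takes different values on any two vertices at distance at most $4$.

**Lemma 4.1.** *There are disjoint sets $A_1,A_2,B\subseteq V(G)$, and an assignment of a **round** in $[k]$ to each vertex of $A_2$, with the following properties.*

(i) *Every vertex has between $\lambda/2$ and $2\lambda$ neighbours in $A_1$, and between $\lambda^3/2$ and $2\lambda^3$ neighbours in $A_2$.*

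(ii) *For all vertices $u,v$, possibly equal, $\big||N(u)\cap N(v)\cap B|-\varepsilon|N(u)\cap N(v)|\big|\le\Delta^{0.6}$.*

(iii) *Call a vertex **clashing** if two of its neighbours in $A_2$ have the same round. Every vertex has at most $\Delta/\lambda^2$ clashing neighbours.*

*Proof.* Put each vertex independently in $A_1$, $A_2$ or $B$ with respective probabilities $\lambda/\Delta$, $\lambda^3/\Delta$ and $\varepsilon$. Each condition in (i) and (ii) fails with probability $e^{-\Omega(\lambda)}$ and shares variables with $\Delta^{O(1)}$ others. The Local Lemma gives the three sets.

Call a pair $\{a,a'\}\subseteq A_2$ heavy if it has at least $\Delta/\lambda^5$ common neighbours, and light otherwise. By (i), each vertex is in at most $2\lambda^8$ heavy pairs. A round will have two coordinates. The first takes at most $2\lambda^8+1$ values and is chosen greedily to differ on heavy pairs. The second is chosen independently and uniformly among $\lceil\lambda^9\rceil$ values. This makes at most $k$ rounds.

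Fix $v$, and give each light pair $\{a,a'\}$ the weight $|N(a)\cap N(a')\cap N(v)|$. The total weight is at most $2\lambda^6\Delta$. The number of clashing neighbours of $v$ is at most the total weight $X$ of the light pairs with equal second coordinates.

Let $j=\lfloor\lambda\rfloor$, and expand $X^j$ as a sum over sequences of pairs. Given the earlier pairs of a sequence, at most $2j^2$ pairs contain no new vertex. Any other pair has equal second coordinates with conditional probability at most $\lambda^{-9}$. Hence
$$\mathbb EX^j\le\big(2\lambda^6\Delta/\lambda^9+2j^2\Delta/\lambda^5\big)^j\le(4\Delta/\lambda^3)^j.$$
So $\Pr(X>\Delta/\lambda^2)\le(4/\lambda)^j$, and the Local Lemma gives (iii). ∎

Set $A=A_1\cup A_2$. The **signature** of a vertex $v$ is
$$\operatorname{sig}(v)=\{(a,\pi(a,v)):a\in N(v)\cap A_1\}.$$
Among the non-clashing vertices outside $A\cup B$, take a maximal family of disjoint pairs whose signatures have a symmetric difference of size at most $\sqrt\lambda$. The vertices in these pairs are **twins**. In each pair we call one twin the **leader** and the other the **follower**.

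A vertex of $A_1$ is a **shared neighbour** of a pair if it is adjacent to both twins with the same type. A twin has at least $\lambda/3$ shared neighbours, and at most $\sqrt\lambda$ other neighbours in $A_1$.

A vertex is **special** if it is in $A\cup B$, is clashing, or is a twin. Otherwise it is **ordinary**. By maximality, the signatures of two ordinary vertices have a symmetric difference of size more than $\sqrt\lambda$.

## 5 Names of the ordinary vertices

In this section, each ordinary vertex receives a random name and each vertex of $A$ receives a table. Some edges can then be read by looking up a name in a table. Lemma 5.3 says that these edges make up for the whole length of the names.

### 5.1 The tables of $A_1$

Let $Q_0$ be the distribution on $\Gamma\cup\{*\}$ that gives mass $3/4$ to $*$ and $1/(4p)$ to each element of $\Gamma$. We need a set $Y$ and maps $h^1,\dots,h^{\Delta^4+1}:Y\to\Gamma\cup\{*\}$ such that, for uniform $y\in Y$, any $\lfloor4\lambda\rfloor$ of the values $h^i(y)$ are independent with law $Q_0$.

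The construction is standard. Over each field of $\mathbb F_2\times\mathbb F_2\times\Gamma$, choose greedily $\Delta^4+1$ vectors of length $O(\lambda\log\Delta)$, any $\lfloor4\lambda\rfloor$ of which are linearly independent. Let $y$ consist of one vector over each field. The scalar products of $y$ with the $i$th vectors form an element of $\mathbb F_2\times\mathbb F_2\times\Gamma$. Let $h^i(y)$ be its last component if the first two are zero, and $*$ otherwise.

Since $|Y|<2^s$, we regard $Y$ as a set of non-zero vectors of $\mathbb F_2^s$. Put
$$t=\big\lfloor\Delta/2-\log(|Y|2^s\Delta^4)\big\rfloor,\qquad M=\big\lceil p^{\Delta/2+2\delta-t}/(|Y|2^s)\big\rceil.$$
A **name** is an element $\nu=(y,z,\sigma')$ of $\mathcal N=Y\times\mathbb F_2^s\times[M]$. Let $K=|\mathcal N|$. We have $\Delta^4\le M=O(\Delta^4)$, $\log K=O(\lambda^2)$, and
$$p^{\Delta/2+2\delta}\le Kp^t\le(1+\Delta^{-4})p^{\Delta/2+2\delta}.\tag{3}$$

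A **table** is a map $\mathcal N\to\Gamma\cup\{*\}$. The table of $a\in A_1$ is $h_a(y,z,\sigma')=h^{c(a)}(y)$. Whenever $a\in A$ has a table $h_a$ and $v$ is an ordinary neighbour of $a$, we set
$$w_{av}(\nu)=\begin{cases}1&\text{if }h_a(\nu)=*,\\ p&\text{if }h_a(\nu)=\pi(a,v),\\ 0&\text{otherwise.}\end{cases}$$
This weight has mean $1$ when $h_a(\nu)$ has law $Q_0$. Reweighting $Q_0$ by it gives the law $Q_{av}$, which has mass $1/4$ on $\pi(a,v)$ and $3/4$ on $*$. In particular, for ordinary $v$,
$$\mu^0_v(\nu)=\frac1K\prod_{a\in N(v)\cap A_1}w_{av}(\nu)$$
is a probability distribution on $\mathcal N$.

Define $\mathcal N_v$ as follows. Start from the support of $\mu^0_v$. Remove the support of $\mu^0_u$ for every ordinary $u$ within distance $2$ of $v$ such that $|\operatorname{sig}(u)\setminus\operatorname{sig}(v)|\ge\sqrt\lambda/2$. The result has the form $\mathcal N_v=Y_v\times\mathbb F_2^s\times[M]$.

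**Lemma 5.1.** *We have $\mu^0_v(\mathcal N_v)\ge1-1/\Delta$. If $u$ and $v$ are distinct ordinary vertices at distance at most $2$, then $Y_u\cap Y_v=\emptyset$.*

*Proof.* Let $u$ and $v$ be as stated. Together they have at most $4\lambda$ neighbours $a$ in $A_1$, and these have distinct values $c(a)$. So under $\mu_v^0$ the values $h_a(\nu)$ are independent, with law $Q_{av}$ if $a\in N(v)$ and law $Q_0$ otherwise.

For each element $(a,\pi(a,u))$ of $\operatorname{sig}(u)\setminus\operatorname{sig}(v)$, we thus have $w_{au}(\nu)=0$ with probability at least $1/8$. The total mass removed is therefore at most $\Delta^2(7/8)^{\sqrt\lambda/2}\le1/\Delta$.

One of the two differences between $\operatorname{sig}(u)$ and $\operatorname{sig}(v)$ has size at least $\sqrt\lambda/2$. This gives the second statement. ∎

Let $\mu_v$ be $\mu^0_v$ conditioned on $\mathcal N_v$. Under $\mu_v$, the three coordinates of the name are independent, and $z$ and $\sigma'$ are uniform.

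### 5.2 The tables of $A_2$

Let $Q$ be the law of a table whose entries are independent with law $Q_0$. Each vertex $v$ receives an independent variable $\omega_v$, consisting of a codebook for $Q$ and a uniform real number. We choose the tables of $A_2$ round by round.

For ordinary $v$ and $0\le i\le k$, put
$$Z_v^i=\sum_{\nu}\mu_v(\nu)\prod_aw_{av}(\nu),$$
where $a$ runs over the neighbours of $v$ in $A_2$ of round at most $i$. Thus $Z^0_v=1$.

Let $a$ have round $i$, and assume the earlier tables have been chosen. For each ordinary neighbour $v$ of $a$, put $R_{av}=Z_v^i/Z_v^{i-1}$. Since $v$ is not clashing, $R_{av}$ is a convex combination of the weights $w_{av}(\nu)$, $\nu\in\mathcal N_v$, with coefficients fixed by the earlier rounds. So it is a function of $h_a|_{\mathcal N_v}$ with values in $[0,p]$ and mean $1$ under $Q$.

The sets $\mathcal N_v$ involved are disjoint by Lemma 5.1. Hence $W_a=\prod_vR_{av}$ also has mean $1$ under $Q$. Apply Lemma 3.1 to $W_a$ and the codebook of $a$. We obtain an index $J_a$, and we let $h_a$ be the table with this index. Note that all the $Z^i_v$ stay positive.

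After the last round, each ordinary vertex $v$ uses its real number to choose a name $\nu_v=(y_v,z_v,\sigma'_v)$. The name $\nu$ is chosen with probability proportional to its term in $Z_v^k$.

An edge $av$ with $a\in A$ and $v$ ordinary is **settled** if $h_a(\nu_v)\ne*$. Whatever the values of the variables $\omega$, we have $\nu_v\in\mathcal N_v$, and every settled edge satisfies $h_a(\nu_v)=\pi(a,v)$.

The **block** of $v$ consists of $\nu_v$ and the entries $h_a(\nu)$ with $a\in N(v)\cap A_2$ and $\nu\in\mathcal N_v$.

**Lemma 5.2.** *The blocks of the ordinary vertices are independent, and $\nu_v$ has law $\mu_v$. Given $\nu_v$, the entries in the block of $v$ are independent. The entry $h_a(\nu)$ has law $Q_{av}$ if $\nu=\nu_v$, and law $Q_0$ otherwise.*

*Proof.* By Lemma 3.1, the tables of $A_2$ have joint density $\prod_aW_a=\prod_vZ^k_v$ with respect to independent samples from $Q$. So the tables and the names have joint density
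$$\prod_{v\text{ ordinary}}\Big(\mu_v(\nu_v)\prod_{a\in N(v)\cap A_2}w_{av}(\nu_v)\Big).$$
Each factor depends on one block only, and different blocks involve different entries. ∎

For ordinary $v$, put $f_{av}=\mathbb E\log R_{av}$ if $a\in N(v)\cap A_2$, and $f_{av}=0$ if $a\in N(v)\cap A_1$.

**Lemma 5.3.** *We have $0\le f_{av}\le1/4$. If the ordinary vertex $v$ has $d$ neighbours in $A$, then*
$$\sum_{a\in N(v)\cap A}f_{av}\le d/4-\log K+O(\lambda/\Delta).$$

*Proof.* Let $a\in N(v)\cap A_2$. Given the earlier rounds, $h_a|_{\mathcal N_v}$ has density $R_{av}$. So the conditional mean of $\log R_{av}$ is $\mathbb E_Q[R_{av}\log R_{av}]$. By convexity, this lies between $0$ and $\mathbb E_Q[w_{av}(\nu)\log w_{av}(\nu)]=1/4$.

Let $v$ have $d_i$ neighbours in $A_i$, and let $j_i$ of the edges to them be settled. The sum in the statement equals $\mathbb E\log Z_v^k$. The term of $\nu_v$ in $Z_v^k$ is
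$$\frac{p^{j_1+j_2}}{K\mu_v^0(\mathcal N_v)}.$$
By Lemmas 5.1 and 5.2, $\mathbb Ej_1=d_1/4+O(\lambda/\Delta)$ and $\mathbb Ej_2=d_2/4$. So the logarithm of this term has mean $d/4-\log K+O(\lambda/\Delta)$.

By Lemma 5.2, the probability that some other term is non-zero is at most $K(7/8)^{d_2}$. In all cases, $Z_v^k\le p^{d_2}$ and the term of $\nu_v$ is at least $1/K$. So the other terms add at most $K(7/8)^{d_2}(d_2+\log K)$ to $\mathbb E\log Z^k_v$. This is $O(1/\Delta)$, because $d_2\ge\lambda^3/2$ and $\log K=O(\lambda^2)$. ∎

## 6 Loads

We now put the remaining edges into a parity system and estimate its loads.

### 6.1 The initial sharing

Let $I$ be the disjoint union of two copies of $[\Delta^4+1]$ and of $Y$, totally ordered with the first copy coming first. Take $\kappa$ from Lemma 2.1.

A vertex $v\in A$ has identifier $c(v)$ in the first copy. Any other special vertex $v$ has identifier $c(v)$ in the second copy. An ordinary vertex $v$ has identifier $y_v$. By Lemma 5.1, any two vertices at distance at most $2$ have different identifiers.

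Let $H$ be obtained from $G$ by deleting the settled edges and the edges between followers and their shared neighbours. Owners and initial shares are defined as follows.

- Let $u$ and $v$ be adjacent ordinary vertices with $y_u<y_v$. Then $uv$ is owned by $u$ alone if $z_u\cdot y_v+z_v\cdot y_u=0$ in $\mathbb F_2$, and by $v$ alone otherwise.
- An edge between a leader and a shared neighbour $a$ is owned by $a$ alone.
- An unsettled edge $av$, with $a\in A$ and $v$ ordinary, is joint. The share of $v$ is $(1+4f_{av})/3$, which lies in $[1/3,2/3]$.
- Every other edge is joint, with both shares equal to $1/2$.

An ordinary vertex $v$ is rigid, with seed $\sigma_v=\sigma'_v$, if $\sigma'_v$ is $(t,S_v,X_v)$-good. Otherwise it is **unlucky**. Unlucky and special vertices are free.

Let $\ell(v)$ be the initial load of $v$. For $a\in A$, let $F_a$ be the sum of $f_{av}$ over the ordinary neighbours $v$ of $a$. Note that $F_a\le\Delta/4$.

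**Lemma 6.1.** *If $v$ is ordinary, then $\mathbb E\ell(v)\le t-\delta$. If $a\in A$, then $\mathbb E\ell(a)\le\Delta/2-F_a+O(1)$.*

*Proof.* Let $av$ be an edge with $a\in A$ and $v$ ordinary. If $a\in A_2$, it is unsettled with probability $3/4$. So it contributes on average $1/4+f_{av}$ to $\ell(v)$ and $1/2-f_{av}$ to $\ell(a)$. If $a\in A_1$, the same holds up to $O(1/\Delta)$.

Every other edge at $v$ contributes $1/2$ on average. By Lemma 5.3 and (3),
$$\mathbb E\ell(v)\le\Delta/2-\log K+O(\lambda/\Delta)\le t-\delta.$$
If $a$ is a shared neighbour of a pair of twins, then its two edges to them contribute $1$ in total. Every remaining edge at $a$ contributes $1/2$. ∎

### 6.2 Fluctuations of the loads

Put $r(v)=\ell(v)-\mathbb E\ell(v)$ if $v$ is ordinary, and $r(v)=0$ otherwise. A single value $r(v)$ may be of order $\sqrt\Delta$, while our slack is only $\delta$. We will therefore need to average $r$.

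Let $P$ be the adjacency matrix of $G$ divided by $\Delta$. It is symmetric, with spectrum in $[-1,1]$. For $\phi:V(G)\to\mathbb R$, put
$$\mathcal E(\phi)=\sum_{uv\in E(G)}(\phi(u)-\phi(v))^2=\Delta\langle\phi,(1-P)\phi\rangle.$$

**Lemma 6.2.** *Let $\phi$ be a fixed function supported in a ball of radius $k+1$. With probability at least $1-5e^{-L}$,*
$$|\langle\phi,r\rangle|\le\sqrt{L\mathcal E(\phi)}+2L^{3/2}\sqrt\Delta\,\|\phi\|_\infty+L\|\phi\|_2\le L^2\sqrt\Delta\,\|\phi\|_2.$$

*Proof.* The second inequality follows from $\mathcal E(\phi)\le2\Delta\|\phi\|_2^2$.

For adjacent ordinary vertices $u$ and $v$, let $g(v,u)$ be $1$ if $v$ owns $uv$, and $-1$ otherwise. For ordinary $v$ we have $r(v)=\frac12\sum_ug(v,u)+\xi(v)$, where $\xi(v)$ comes from the edges to $A$. By Lemma 5.2, the $\xi(v)$ are independent. They have mean $0$ and absolute value at most $3\lambda^3$. By Hoeffding's inequality, $|\sum_v\phi(v)\xi(v)|\le L\|\phi\|_2$ except with probability at most $2e^{-L}$.

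For the other part, condition on all the $y_v$ and reveal the $z_v$ one at a time. This part equals $\sum_vD_v$, where
$$D_v=\sum_u\tfrac12(\phi(v)-\phi(u))\,g(v,u)$$
and $u$ runs over the earlier ordinary neighbours of $v$. Up to a fixed sign, $g(v,u)=(-1)^{z_u\cdot y_v+z_v\cdot y_u}$.

The vectors $y_u$ in this sum are distinct and non-zero. So, as functions of $z_v$, the $g(v,u)$ are orthonormal with mean $0$. Hence the $D_v$ are martingale differences, and their conditional variances sum to at most $V=\mathcal E(\phi)/4$.

Put $C=2\sqrt{L\Delta}\,\|\phi\|_\infty$. For a fixed value of $z_v$, the $g(v,u)$ are independent uniform signs, since $y_v\ne0$. So $|D_v|>C$ has probability at most $2e^{-2L}$. There are $2^s$ values of $z_v$ and at most $\Delta^{k+3}$ relevant vertices $v$. Thus, except with probability at most $e^{-L}$, we have $\max_{z_v}|D_v|\le C$ for every $v$.

This maximum is known before $z_v$ is revealed. Replacing $D_v$ by $0$ whenever it exceeds $C$ gives a martingale with differences bounded by $C$ and total conditional variance at most $V$. By Freedman's inequality [12], such a martingale exceeds $\sqrt{2LV}+LC$ in absolute value with probability at most $2e^{-L}$. ∎

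We average with the Dirichlet kernel, as in the classical Chebyshev acceleration of iterative methods. Let $T_j$ be the Chebyshev polynomials, and put
$$q=\frac{1+2T_1+\dots+2T_k}{2k+1},\qquad\text{so that}\qquad q(\cos\theta)=\frac{\sin((k+\frac12)\theta)}{(2k+1)\sin(\theta/2)}.$$
We have $q(1)=1$. On $[-1,1]$ we have $|T_j|\le 1$ and $|T_j'|\le j^2$, and so
$$|q|\le1,\qquad|q'|\le k^2,\qquad(1-x)q(x)^2\le k^{-2}.\tag{4}$$
The polynomial $\tilde q(x)=(1-q(x))/(1-x)$ therefore satisfies $|\tilde q|\le k^2$ on $[-1,1]$. Put $\gamma=\tilde q(P)Pr$. Then
$$Pr-(1-P)\gamma=q(P)Pr.\tag{5}$$

Let $d_B(v)=|N(v)\cap B|$. By Lemma 4.1 (ii), $d_B(v)=(1+O(\Delta^{-0.3}))\varepsilon\Delta$. For $b\in B$, define two functions supported on $N(b)$ by
$$\psi_b(v)=\frac{\varepsilon}{d_B(v)}-\frac1\Delta,\qquad\zeta_b(v)=\frac1\Delta\Big(\frac{\mathbf 1_B(v)}{\varepsilon}-1\Big)\qquad(v\in N(b)).$$

In the next lemma, the expectations used to define $f_{av}$ and $r$ remain those of the original probability space.

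**Lemma 6.3.** *Values can be given to the variables $\omega_v$ so that the following hold.*

(i) *They take at most $p^{\sqrt\Delta}$ distinct values.*

(ii) *Every vertex has at most $\sqrt\Delta$ unlucky neighbours.*

(iii) *$\ell(a)\le\Delta/2-F_a+\Delta^{0.7}$ for all $a\in A$, and $\log J_a\le F_a+2\Delta^{0.7}$ for all $a\in A_2$.*

(iv) *$|r(v)|\le\Delta^{0.6}$ for all $v$. For all $b\in B$, we have $|\gamma(b)|\le\lambda^{75}$, and each of $\langle\psi_b,r\rangle$, $\langle\zeta_b,\gamma\rangle$ and $(q(P)Pr)(b)$ has absolute value at most $\delta^2$.*

*Proof.* We first show that, at a given vertex, each of (ii)–(iv) fails with probability $O(e^{-L})$.

(ii) The sets $S_v$ and $X_v$ are determined by the pairs $(y_u,z_u)$ and the set of settled edges. By Lemma 5.2, given these data, the $\sigma'_v$ are independent and uniform. Moreover $|X_v|\ge d_B(v)\ge\Delta^{0.8}$. By Lemma 2.1 (ii), the number of unlucky neighbours of a vertex is dominated by a binomial variable with parameters $\Delta$ and $1/\Delta$. It exceeds $\sqrt\Delta$ with probability at most $e^{-\sqrt\Delta}$.

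(iii) By Lemma 5.2, $\ell(a)$ is a sum of at most $\Delta$ independent terms in $[0,1]$. By Lemma 6.1 and Hoeffding's inequality, the first bound fails with probability $e^{-\Omega(\Delta^{0.4})}$.

The terms of $\log W_a=\sum_v\log R_{av}$ are also independent, and each is at most $1$. Their second moments are at most $p$. Indeed, given the earlier rounds, the second moment is $\mathbb E_Q[R_{av}\log^2R_{av}]$, and $x\log^2x\le p$ on $[0,p]$. By the one-sided Bernstein inequality, $\log W_a\le F_a+\Delta^{0.7}$ except with probability $e^{-\Omega(\Delta^{0.4})}$.

By Lemma 3.1, $\tau_{J_a}\le\Delta W_a$ except with probability $e^{-\Delta}$. When both bounds hold, $J_a$ is at most the number of Poisson points in $[0,\Delta p^{F_a+\Delta^{0.7}}]$. By Markov's inequality, this number exceeds $p^{F_a+2\Delta^{0.7}}$ with probability at most $\Delta p^{-\Delta^{0.7}}$.

(iv) Each of the five quantities has the form $\langle\phi,r\rangle$ with $\phi$ as in Lemma 6.2. For the first four we use the bound $L^2\sqrt\Delta\|\phi\|_2$. Note that $\|P\mathbf 1_u\|_2=\Delta^{-1/2}$ for every vertex $u$.

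- For $r(v)$, take $\phi=\mathbf 1_v$. The bound is $L^2\sqrt\Delta\le\Delta^{0.6}$.
- For $\gamma(b)$, take $\phi=\tilde q(P)P\mathbf 1_b$. The bound is at most $L^2k^2=O(\lambda^{74})$.
- For $\phi=\psi_b$, we have $\|\phi\|_2=O(\Delta^{-0.8})$. The bound is $O(L^2\Delta^{-0.3})$.
- For $\langle\zeta_b,\gamma\rangle$, take $\phi=\tilde q(P)P\zeta_b$. Lemma 4.1 (ii) gives $\|P\zeta_b\|_\infty\le\Delta^{-1.3}$. Also $\|P\zeta_b\|_1\le\|\zeta_b\|_1\le3$, so $\|P\zeta_b\|_2\le2\Delta^{-0.65}$. The bound is at most $2L^2k^2\Delta^{-0.15}=O(\lambda^{-76})$.

For the last quantity, take $\phi=q(P)P\mathbf 1_b$. By (4), $\mathcal E(\phi)\le k^{-2}$ and $\|\phi\|_2\le\Delta^{-1/2}$. Write $q(x)=q(0)+xq_1(x)$, so that $|q_1|\le k^2$ on $[-1,1]$. For every $u$,
$$|\phi(u)|\le1/\Delta+|\langle P\mathbf 1_u,q_1(P)P\mathbf 1_b\rangle|\le2k^2/\Delta.$$
The first bound of Lemma 6.2 is thus at most $\sqrt L/k+O(L^{3/2}k^2\Delta^{-1/2})\le\delta^2$.

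It remains to apply Lemma 3.2 with $\rho=4k$. The bad event at $v$ is the failure of one of (ii)–(iv) at $v$. A table of round $i$ depends on the variables $\omega$ within distance $2i$. So a name depends on those within distance $2k+1$, and the bad event depends on those within distance $\rho$ of $v$.

Label each ball of radius $\rho$ with the types, the map $c$, the sets $A_1,A_2,B$, the rounds, the set of ordinary vertices and the ordered pairs of twins. The distribution $\mu_u$ is determined by the labels within distance $3$ of $u$. By Lemma 5.2, so are the numbers $f_{au}$. Hence isomorphic labelled balls, enumerated correspondingly, give the same set $\mathcal B_v$.

A ball has at most $\Delta^{\rho+1}$ vertices. With $N=\Delta^{2\rho+1}$, there are thus at most $2^{O(\Delta N)}\le2^{N^2}$ labelled balls up to isomorphism. Finally $\log N=O(k\log\Delta)=o(L)$. So each bad event has probability at most $1/(10N)$, and $N^7\le p^{\sqrt\Delta}$. ∎

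## 7 The colouring

In this section, we define the colours, correct the initial sharing, and complete the proof of Theorem 1.4. Fix values as in Lemma 6.3, and number the distinct codebooks that occur.

The colour of a rigid vertex $v$ will be a pair $(\nu_v,x_v)\in\mathcal N\times\Gamma^t$. Its capacity is $t_v=t$.

Free vertices use a separate palette, made of the words of length $\Lambda=\lfloor\Delta/2-\log\Delta\rfloor$ over $\Gamma$. The word of $v$ consists of a **header** followed by a vector $x_v$. The capacity $t_v$ is $\Lambda$ minus the length of the header.

Every header starts with fields of fixed length $O(\log\Delta)$. They give the length of the header, the identifier, the seed $\sigma_v$ (still to be chosen), and the kind of the vertex: in $A_1$, in $A_2$, twin, unlucky, or other. Three kinds of vertices record more.

- An unlucky vertex records its name. Its header has length at most $\log K+O(\log\Delta)$.
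- A vertex $a\in A_2$ records the number of its codebook and the index $J_a$. By Lemma 6.3, its header has length at most $F_a+O(\Delta^{0.7})$.
- A twin records the identifier of the leader of its pair, and the list of the values $c(a)$ of its non-shared neighbours $a\in A_1$. Its header has length $O(\sqrt\lambda\log\Delta)$.

All capacities are at least $\Delta/5$, and they do not depend on the seeds still to be chosen. Thus $H$ is a parity system.

**Lemma 7.1.** *This parity system has a sharing in which every vertex $v$ has load at most $t_v$.*

*Proof.* We first observe that
$$\ell(v)-t_v\le\eta(v),\qquad\text{where}\quad\eta(v)=r(v)-\delta+\beta(v),$$
for a non-negative function $\beta$ chosen as follows.

- For a rigid vertex, $\beta=0$, by Lemma 6.1.
- For a twin, $\beta=0$. Its load is at most $\Delta/2-\lambda/6$ and its capacity is $\Delta/2-o(\lambda)$.
- For a vertex of $A$, $\beta=O(\Delta^{0.7})$, by Lemma 6.3 (iii).
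- For an unlucky vertex, $\beta=O(\log\Delta)$, by Lemma 6.1 and (3).
- For the remaining vertices, which are clashing or in $B$, $\beta=O(\log\Delta)$, since their load is $\Delta/2$.

By Lemmas 4.1 and 6.3 (ii), every vertex $b$ satisfies
$$\sum_{v\in N(b)}\beta(v)=O\big(\lambda^3\Delta^{0.7}+(\varepsilon\Delta+\Delta/\lambda^2+\sqrt\Delta)\log\Delta\big)=o(\delta\Delta).\tag{6}$$

Every edge with an end in $B$ is joint, with initial shares $1/2$. We say that $v$ **passes** an amount, possibly negative, to a neighbour $u$ if this amount is moved from the share of $v$ in $uv$ to the share of $u$. We make two changes.

1. Every vertex $v$ passes $\eta(v)/d_B(v)$ to each of its neighbours in $B$.
2. For each edge $bb'$ inside $B$, the vertex $b$ passes $(\gamma(b)-\gamma(b'))/(\varepsilon^2\Delta)$ to $b'$. This is done once per edge, and does not depend on which end is called $b$.

By Lemma 6.3 (iv), all these amounts are $O(\Delta^{-0.2})$, so we still have a sharing. The load of a vertex $v\notin B$ has decreased by $\eta(v)$, so it is now at most $t_v$.

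Let $b\in B$, and let $\ell'(b)$ be its new load. Then
$$\varepsilon(\ell'(b)-t_b)\le\sum_{v\in N(b)}\frac{\varepsilon\,\eta(v)}{d_B(v)}-\frac1{\varepsilon\Delta}\sum_{b'\in N(b)\cap B}(\gamma(b)-\gamma(b')).$$
By (6), the first sum equals
$$(Pr)(b)+\langle\psi_b,r\rangle-(1+o(1))\delta.$$
The subtracted term equals
$$\frac{d_B(b)}{\varepsilon\Delta}\gamma(b)-(P\gamma)(b)-\langle\zeta_b,\gamma\rangle=((1-P)\gamma)(b)-\langle\zeta_b,\gamma\rangle+O(\lambda^{75}\Delta^{-0.3}).$$
By (5) and Lemma 6.3 (iv), we get
$$\varepsilon(\ell'(b)-t_b)\le(q(P)Pr)(b)+\langle\psi_b,r\rangle+\langle\zeta_b,\gamma\rangle-(1+o(1))\delta<0.$$
So the load of $b$ is also at most its capacity. ∎

*Proof of Theorem 1.4.* The lower bound was proved in Subsection 1.2. By Lemmas 7.1 and 2.2, we can choose seeds for the free vertices, and vectors $x_v$, so that (2) holds with right-hand side $\pi(u,v)$ for every edge $uv$ of $H$ with $\iota(u)<\iota(v)$. This defines the colours of all vertices.

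Let $uv$ be an edge of $G$. The colour of a vertex determines its identifier, so $u$ and $v$ have different colours. Assume $\iota(u)<\iota(v)$. If exactly one of them is in $A$, then it is $u$. We recover $\pi(u,v)$, and hence $\pi(v,u)$, from the two colours as follows.

- Suppose $u\in A$ and $v$ is ordinary. The colour of $u$ determines the table $h_u$, and the colour of $v$ determines $\nu_v$. If $h_u(\nu_v)\ne*$, then $uv$ is settled and $\pi(u,v)=h_u(\nu_v)$.
- Suppose $u\in A_1$ and $v$ is a twin whose list does not contain $c(u)$. Then $u$ is a shared neighbour. Let $v^*$ be the leader of the pair, whose identifier is recorded by $v$. We have $\pi(u,v)=\pi(u,v^*)=x_u\cdot\kappa_{t_u}(\sigma_u,\iota(v^*))$.
- In all remaining cases, $uv$ is an edge of $H$. If both ends are ordinary, their names determine its owner, and otherwise it is joint. So the colours determine the left-hand side of (2), which is $\pi(u,v)$.

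We have therefore obtained a colouring of $G$. By (3), its number of colours is at most
$$Kp^t+p^\Lambda\le\big((1+\Delta^{-4})p^{2\delta}+\Delta^{-1}\big)p^{\Delta/2}=(1+O(\Delta^{-1/1000}))\,p^{\Delta/2}.$$
This proves the upper bound. ∎

## References

[1] N. Alon. Asymptotically optimal induced universal graphs. *Geom. Funct. Anal.* 27 (2017), 1–32.

[2] N. Alon and J. H. Spencer. *The Probabilistic Method*, 4th edition. Wiley, 2016.

[3] S. Alstrup, H. Kaplan, M. Thorup and U. Zwick. Adjacency labeling schemes and induced-universal graphs. *SIAM J. Discrete Math.* 33 (2019), 116–137.

[4] J. Bang-Jensen, J. Costa Ferreira da Silva and F. Havet. On the inversion number of oriented graphs. *Discrete Math. Theor. Comput. Sci.* 23(2) (2022), Article 8.

[5] H. Belkhechine, M. Bouaziz, I. Boudabbous and M. Pouzet. Inversion dans les tournois. *C. R. Math. Acad. Sci. Paris* 348 (2010).

[6] S. Boucheron, G. Lugosi and P. Massart. *Concentration Inequalities*. Oxford University Press, 2013.

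[7] A. Clow and L. Stacho. Oriented colouring graphs of bounded degree and degeneracy. arXiv:2304.09320.

[8] B. Courcelle. The monadic second order logic of graphs VI: on several representations of graphs by relational structures. *Discrete Appl. Math.* 54 (1994).

[9] S. Das, S. Nandi and S. Sen. On chromatic number of colored mixed graphs. *Proc. CALDAM 2017*.

[10] M. Dietzfelbinger and R. Pagh. Succinct data structures for retrieval and approximate membership. *Proc. ICALP 2008*.

[11] J. Edmonds and D. R. Fulkerson. Transversals and matroid partition. *J. Res. Nat. Bur. Standards* 69B (1965).

[12] D. A. Freedman. On tail probabilities for martingales. *Ann. Probab.* 3 (1975).

[13] K. Gunderson and JD Nir. The oriented chromatic number of random graphs of bounded degree. arXiv:2202.12323.

[14] G. Guśpiel and G. Gutowski. Universal targets for homomorphisms of edge-colored graphs. arXiv:1508.06454.

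[15] F. Havet, F. Hörsch and C. Rambaud. Diameter of the inversion graph. arXiv:2405.04119.

[16] S. Jaggi, P. Sanders, P. A. Chou, M. Effros, S. Egner, K. Jain and L. Tolhuizen. Polynomial time algorithms for multicast network code construction. *IEEE Trans. Inform. Theory* 51 (2005).

[17] A. V. Kostochka, É. Sopena and X. Zhu. Acyclic and oriented chromatic numbers of graphs. *J. Graph Theory* 24 (1997), 331–340.

[18] C. T. Li and A. El Gamal. Strong functional representation lemma and applications to coding theorems. *IEEE Trans. Inform. Theory* 64 (2018).

[19] J. Nešetřil and A. Raspaud. Colored homomorphisms of colored mixed graphs. *J. Combin. Theory Ser. B* 80 (2000).

[20] I. Newman. Private vs. common random bits in communication complexity. *Inform. Process. Lett.* 39 (1991).

[21] É. Sopena. The chromatic number of oriented graphs. *J. Graph Theory* 25 (1997).
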